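# Uniform boundedness of preperiodic points over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the function-field Morton–Silverman conjecture for endomorphisms of $\mathbb P^N$ over complex function fields, in every dimension and degree. The constants depend only on the dimension, the degree and the gonality. We also prove the dynamical Lang–Silverman height bound in this generality. Over number fields, we deduce both conjectures from Vojta's conjecture.

## 1. Introduction

Ji and Yap [JY] use ultrafilter degenerations to bound uniformly the preperiodic points of split maps that lie on a subvariety. The central uniformity problem of the subject concerns preperiodic points that are instead constrained to be *rational*. Morton and Silverman [MS] conjectured that a degree $d$ endomorphism of $\mathbb P^N$ over a number field $K$ has at most $C(N,d,[K:\mathbb Q])$ rational preperiodic points. Silverman [Si, Conj. 4.98] conjectured a matching lower bound for canonical heights. Over function fields, the gonality replaces $[K:\mathbb Q]$.

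The best previous results are as follows.

* For a fixed map over a function field, the points of height zero are described, without uniformity, by Baker [Ba], Chatzidakis–Hrushovski [CH] and Gauthier–Vigny [GV].
* Doyle and Poonen [DP] proved uniform boundedness for $z^d+c$ over function fields.
* Ji and Xie state the general function-field problem as the *Geometric Uniform Boundedness Conjecture* [JX, Conj. 1.12]. They prove it for maps lying over a fixed curve in moduli space, with a constant depending on the curve. For $N\ge2$ they assume that the curve has bifurcations.
* Looper and Yap [LY] proved the function-field analogues of both conjectures for abelian varieties. Gao and Gu [GG] gave a second proof.
* Looper [Lo] proved both conjectures for one-variable polynomials, assuming the $abcd$ conjecture. Over a fixed number field, R. Zhang [Zh] proved uniform boundedness for $z^d+c$ with $d\ge4$.

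To my knowledge, the function-field conjecture was open even for cubic polynomials over $\mathbb C(t)$.

### Results

Let $K=\mathbb C(B)$, where $B$ is a smooth projective curve. The height of a point of $\mathbb P^N(K)$ is the degree of the corresponding map $B\to\mathbb P^N$. For an endomorphism $f$ of degree $d\ge2$, put $\hat h_f=\lim d^{-m}h\circ f^m$.

Fix a projective embedding, over $\mathbb Q$, of the moduli space of such maps, and let $h_{\mathcal M}(f)$ be the resulting height. It vanishes exactly when $f$ is isotrivial. A subvariety $Z$ is *isotrivial periodic* if $f^p(Z)=Z$ for some $p\ge1$ and the normalization of $(Z,f^p)$ is isomorphic over $\overline K$ to a pair defined over $\mathbb C$. The degree of a closed set is the sum of the degrees of its components.

Below, $C\in\mathbb N$ and $c>0$ depend only on $N,d,D$.

**Theorem A.** *Let $K$ have gonality at most $D$, and let $f$ be a degree $d$ endomorphism of $\mathbb P^N_K$. Let $Y$ be the Zariski closure of the set of $K$-rational periodic points. Then:*

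1. *$\deg Y\le C$;*
2. *$f^C(P)\in Y$ for every $P\in\mathbb P^N(K)$ with $\hat h_f(P)=0$;*
3. *every positive-dimensional component of $Y$ is isotrivial periodic.*

*In particular, the number of $K$-rational preperiodic points is either infinite or at most $Cd^{NC}$. It is finite unless $f$ has an isotrivial periodic subvariety of positive dimension.*

The next statement is the conjecture of [JX], with a degree bound added.

**Theorem B.** *Let $f$ be a non-isotrivial degree $d$ endomorphism of $\mathbb P^N$ over a complex function field $K$. All preperiodic points $x\in\mathbb P^N(\overline K)$ such that $K(x)$ has gonality at most $D$ lie on one hypersurface of degree at most $C$. For $N=1$, there are at most $C$ such points.*

**Theorem C.** *Let $K,f$ be as in Theorem A, with $f$ non-isotrivial. The set*
$$\{P\in\mathbb P^N(K):\hat h_f(P)\le c\,h_{\mathcal M}(f)\}$$
*lies in a proper forward-invariant closed subset of degree at most $C$. In particular, $\hat h_f(P)>c\,h_{\mathcal M}(f)$ whenever $P\in\mathbb P^N(K)$ has Zariski dense orbit.*

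Our result over number fields is conditional. It uses only the following case of Vojta's conjecture [Vo, Conj. 3.4.3].

**(V)** Let $Z/\mathbb Q$ be a smooth projective variety, $A$ an ample divisor, and $\varepsilon>0$. Then $h_{K_Z}\le\varepsilon h_A+O(1)$ on the rational points outside a proper closed subset.

**Theorem D.** *Assume (V). Then the Morton–Silverman conjecture holds for all $N$ and $d$. Theorem C also holds for all maps over number fields of degree at most $D$, with $\max(1,h_{\mathcal M}(f))$ in place of $h_{\mathcal M}(f)$.*

The constants are not effective.

### Method

Weil restriction reduces the problem to polarized systems over $\mathbb C(t)$. We then degenerate along an ultrafilter, rescaling the global height as in the theory of globally valued fields [BDHS].

Small points are rational curves in the total space. Their tangent vectors annihilate any part of the cotangent bundle of positive slope (§4). Such a part would produce an invariant differential form of positive degree, and these do not exist (§3). So the relative canonical class has negligible degree on small points (§§5–6). Semipositivity then gives coordinates in which the system has negligible height (§7).

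The proof borrows Yuan's use of Siu's inequality [Yu], Jouanolou's argument on invariant hypersurfaces [Jo], Bogomolov's covering trick, and the fibre powers of Caporaso–Harris–Mazur [CHM]. Differentiating sections to produce foliations goes back to Grauert and Bogomolov.

## 2. The key theorem

Let $(K_0,k_0)$ be $(\mathbb C(t),\mathbb C)$ or $(\mathbb Q,\mathbb Q)$. A *system* is a pair $(X,f)$ such that:

* $X\subset\mathbb P^N$ is normal and geometrically integral, of dimension $n\ge1$ and degree $\delta$, and is embedded by the complete linear system of $L=\mathcal O_X(1)$;
* $f:X\to X$ is given by forms of degree $d\ge2$ with no common zero on $X$.

For a system over $K_0$, let $h(X,f)$ be the height of the Chow form of the graph of $f$, minimized over projective coordinate changes over $K_0$. If $K_0=\mathbb Q$, add $1$ to this minimum. Thus $h(X,f)=0$ means that $K_0=\mathbb C(t)$ and that the system is defined over $\mathbb C$ in suitable coordinates.

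Fix a nonprincipal ultrafilter on $\mathbb N$. Limits in $i$, and the symbols $O$ and $o$, refer to it. Statements involving $i$ are meant for almost all $i$.

Let $K_0^*$ be the ultrapower. Varieties and maps over $K_0^*$ correspond to sequences of varieties and maps over $K_0$ of bounded degree. Constructible properties pass in both directions.

**Theorem 2.1.** *Let $(X,f)=(X_i,f_i)_i$ be a system over $K_0^*$ with $h_i:=h(X_i,f_i)>0$. If $K_0=\mathbb Q$, assume (V). Then*
$$\Pi=\{(P_i)\in X(K_0^*):\hat h_{f_i}(P_i)=o(h_i)\}$$
*is not Zariski dense in $X$.*

Until the end of §7 we suppose that $\Pi$ is dense, and we use coordinates realizing the minima $h_i$. Note that $f(\Pi)\subset\Pi$. If $K_0=\mathbb Q$, then $h_i\to\infty$, since otherwise Northcott's theorem would make $\Pi$ finite. Hence in both cases
$$F=\{(a_i):h(a_i)=O(h_i)\},\qquad F_0=\{(a_i):h(a_i)=o(h_i)\}$$
are subfields of $K_0^*$.

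In characteristic zero, a variety is defined over the field of its Chow coordinates. So we may regard $(X,f)$ as a system over $F$. We put $M=F(X)$. The Nullstellensatz over $F$ gives $|h\circ f_i-dh|=O(h_i)$. Therefore
$$|\hat h_{f_i}-d^{-m}h\circ f_i^m|\le C_0d^{-m}h_i\qquad(m\ge0).\tag{2.1}$$

A *chart* of $X^r$ is a smooth projective $k_0$-variety $W$ with a $k_0$-embedding $k_0(W)\subset F(X^r)$. Given finitely many charts and rational functions, there is a larger chart that dominates these charts and on which the functions are morphisms to $\mathbb P^1$.

A point $P\in X^r(F)$ in the domain of $X^r\dashrightarrow W$ gives points $P_i\in W(K_0)$. For a divisor $\mathcal D$ on $W$, put
$$\mathcal D\cdot P=\lim h_{\mathcal D}(P_i)/h_i .$$
This is linear and functorial in $\mathcal D$. It is nonnegative if $\mathcal D$ is effective and does not contain $P$. By (2.1), it is bounded as $P$ varies in $\Pi^r$. Over $\mathbb C(t)$ we regard $P_i$ as a map $\mathbb P^1\to W$ and take $h_{\mathcal D}(P_i)=\deg P_i^*\mathcal D$.

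"For *general* $P\in\Pi^r$" means for all $P\in\Pi^r$ in a nonempty open subset of $X^r$. This subset may depend on all data chosen so far, including $\varepsilon$.

## 3. A single system over $\mathbb C(t)$

In this section only, $(X,f)$ is one system over $\mathbb C(t)$. A *model* is a smooth projective complex variety $\mathcal X$ with the same function field as $X$, on which $t$ and the map to $\mathbb P^N$ are morphisms. We identify divisors with their pullbacks to higher models.

Let $T$ be the class of a fibre of $t$, let $H$ be the hyperplane class, and put $H_m=d^{-m}(f^m)^*H$. There is an effective divisor $\Sigma$ on $\mathbb P^1$ such that $f^*H-dH$ is equivalent to a vertical divisor lying between $\pm t^*\Sigma$. Summing a geometric series gives, up to $\mathbb Q$-linear equivalence,
$$-d^{-m}t^*\Sigma\le H_{m'}-H_m\le d^{-m}t^*\Sigma\qquad(m'\ge m).\tag{3.1}$$
Hence the limit
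$$\beta(\mathcal D)=\delta^{-1}\lim_m\mathcal D\cdot H_m^n$$
exists for every divisor $\mathcal D$ on every model. It is nonnegative on effective divisors, and $\beta(T)=1$. Since $\deg f=d^n$, we also have $\beta(f^*\mathcal D)=\beta(\mathcal D)$.

**Lemma 3.1.** *Let $\mathcal Z$ be a projective variety of dimension $s=n+r+1$, mapping onto a model $\mathcal X$ that carries $H_m$. Let $G$ be a nef $\mathbb Q$-divisor on $\mathcal Z$ and $A$ a nef $\mathbb Q$-divisor on $\mathcal X$. Suppose that $k\ge1$ and*
$$k\,(G-A)^{r+1}H_m^n>s2^s\max_{j<n}G^{s-1-j}H_m^jA .$$
*Then $G-A+kH_m$ is big.*

*Proof.* Products of more than $n+1$ classes from $\mathcal X$ vanish. Hence
$$(G+kH_m)^s-s(G+kH_m)^{s-1}A\ \ge\ \binom snk^n(G-A)^{r+1}H_m^n-s\sum_{j<n}\binom{s-1}jk^jG^{s-1-j}H_m^jA .$$
The right side is positive, so Siu's criterion [La, Thm 2.2.15] applies. ∎

The next lemma turns bigness into sections of controlled degree.

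**Lemma 3.2.** *Let $\mathcal Z\subset\mathbb P^1\times\mathbb P^a$ be a variety of dimension $s$ dominating $\mathbb P^1$. Let $T,G$ be the two hyperplane classes, and put $\eta=G^s\mathcal Z$ and $\nu=G^{s-1}T\mathcal Z$. If $\mathcal D$ is a big Cartier divisor on $\mathcal Z$, then $\mathcal D+\nu G+(\eta+s-1)T$ has a nonzero section on the normalization of $\mathcal Z$.*

*Proof.* On a resolution $\widetilde{\mathcal Z}$, write $\mathcal D\sim_{\mathbb Q}E\ge0$. By Nadel vanishing [La, Thm 9.4.8], the sheaves
$$\mathcal O\big(K_{\widetilde{\mathcal Z}}+\mathcal D+j(G+T)\big)\otimes\mathcal J(E),\qquad j\ge1,$$
have no higher cohomology. Their Euler characteristic is a polynomial of degree $s$ in $j$, so it is nonzero for some $1\le j\le s+1$. Thus $K_{\widetilde{\mathcal Z}}+\mathcal D+(s+1)(G+T)$ has a nonzero section.

A general linear projection maps $\mathcal Z$ finitely and birationally onto a hypersurface of class $\eta T+\nu G$ in $\mathbb P^1\times\mathbb P^s$. By adjunction, the canonical class of the normalization is $(\eta-2)T+(\nu-s-1)G$ minus the effective conductor. Push the divisor of our section to the normalization and add the conductor. ∎

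**Proposition 3.3.** *Let $\mathcal L$ be a line bundle on a model $\mathcal X$, with a nonzero map $\mathcal L\to\Omega^q_{\mathcal X}$. Let $\omega$ be a rational form that generically spans the image. Suppose that $f^*\omega\in\mathbb C(\mathcal X)\,\omega$ and $dt\wedge\omega\ne0$. Then $\beta(\mathcal L)\le0$.*

*Proof.* It suffices to show that $b:=\beta(\operatorname{div}_{\mathcal X}\omega)\le0$ on some higher model, which we still call $\mathcal X$.

Let $E=\{y=0\}$ be a prime divisor, and put $\omega_0=y^{-\operatorname{ord}_E\omega}\omega$. Call $E$ *tangent* if $(dy/y)\wedge\omega_0$ is regular along $E$. The order $\ell_E$ of $\omega$ as a section of $\Omega^q(\log E)$ is $\operatorname{ord}_E\omega+1$ if $E$ is tangent, and $\operatorname{ord}_E\omega$ otherwise.

**Step 1: tangent divisors.** The field $\kappa=\{g:dg\wedge\omega=0\}$ is algebraically closed in $\mathbb C(\mathcal X)$. We may assume that it is the function field of the base of a fibration $\rho:\mathcal X\to Y$, where $Y$ may be a point. For a transcendence basis $(g_j)$ of $\kappa$, we can write
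$$\omega=dg_1\wedge\dots\wedge dg_a\wedge\omega' .$$
Regard $\omega'$ as a form of degree $q'=q-a$ on the generic fibre $\mathcal X_\kappa$. On that fibre, $dg\wedge\omega'=0$ only for $g\in\kappa$.

We claim that only finitely many tangent divisors dominate $Y$. Suppose not. Consider the rational $1$-forms on $\mathcal X_\kappa$ that are locally a regular form plus a $\kappa$-linear combination of forms $dy/y$ attached to tangent divisors. The obstruction to prescribing the coefficients lies in $H^1(\mathcal X_\kappa,\Omega^1)$. So these forms make up an infinite-dimensional $\kappa$-space. They are closed, being logarithmic on a resolution [De].

For each such form $\xi$, the product $\xi\wedge\omega'$ lies in the finite-dimensional space $H^0(\mathcal X_\kappa,\Omega^{q'+1}(-\operatorname{div}\omega'))$. So the subspace $\Xi$ defined by $\xi\wedge\omega'=0$ is still infinite-dimensional.

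Choose a maximal family $\xi_1,\dots,\xi_r\in\Xi$ that is independent over $\mathbb C(\mathcal X)$. If $\sum u_j\xi_j\in\Xi$, closedness gives $\sum du_j\wedge\xi_j=0$. Hence each $du_j$ lies in the span of $\xi_1,\dots,\xi_r$. So $du_j\wedge\omega'=0$ and $u_j\in\kappa$. Thus $\dim_\kappa\Xi=r$, a contradiction.

Spread $X$ out to a normal projective family $X^\circ$ over an open subset of $\mathbb P^1$, on which $f$ is finite. By the claim, we may choose $\mathcal X$ dominating a compactification of $X^\circ$, together with a simple normal crossing (snc) divisor $\Delta$, such that:

* $\mathcal X\setminus\Delta$ is an open subset of $X^\circ$;
* $\Delta$ contains all tangent divisors dominating $Y$.

Let $\mathcal D$ be the sum of $\operatorname{div}\omega$ and the tangent components of $\Delta$. Then $\omega$ defines a map $\mathcal O(\mathcal D)\to\Omega^q(\log\Delta)$.

**Step 2: averaging.** Resolve $f^m$ by morphisms $p,p':\mathcal X_m\to\mathcal X$, with $p$ birational and $p'=f^mp$. Put
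$$\Lambda_m=d^{-nm}p'_*p^*\operatorname{div}_{\mathcal X}\big((f^m)^*\omega\big).$$
By hypothesis, $\operatorname{div}_{\mathcal X}((f^m)^*\omega)\sim\operatorname{div}\omega$.

Let $b_1<b<b_2$ with $b_1,b_2$ rational. Lemma 3.1 with $r=0$ gives $k$ such that
$$\operatorname{div}\omega-b_1T+kH_m\quad\text{and}\quad b_2T-\operatorname{div}\omega+kH_m$$
are big for all large $m$. Pushing forward by $p'$, we see that
$$\Lambda_m-b_1T+kd^{-m}H\quad\text{and}\quad b_2T-\Lambda_m+kd^{-m}H$$
are pseudoeffective. Their sum tends to $(b_2-b_1)T$, and the pseudoeffective cone contains no line. Letting $b_1,b_2\to b$, we conclude that $\Lambda_m\to bT$ in $N^1(\mathcal X)_{\mathbb R}$.

Let $E'\subset\mathcal X_m$ be a prime divisor that $p'$ maps onto $E$, with ramification index $e$. At the generic point of $E'$, the map $p'$ identifies the sheaves of logarithmic forms. Therefore
$$\operatorname{ord}_{E'}p^*\operatorname{div}_{\mathcal X}((f^m)^*\omega)\le\operatorname{ord}_{E'}(p'^*\omega)\le e\,\ell_E .$$
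The second inequality is an equality if $E$ is not tangent. The first is an equality if $E\not\subset\Delta$: then $E'$ is a divisor of $X^\circ$, so it is not $p$-exceptional.

Sum over all $E'$, using $\sum e\,[\mathbb C(E'):\mathbb C(E)]=d^{nm}$. We find that the part of $\mathcal D-\Lambda_m$ dominating $Y$ is effective and supported on $\Delta$.

Let $\Phi$ be a very general fibre of $\rho$. In the limit, $(\mathcal D-bT)|_\Phi$ lies in the polyhedral cone of $N^1(\Phi)_{\mathbb R}$ spanned by the components of $\Delta|_\Phi$.

**Step 3: the covering trick.** Suppose that $b>0$, and take a rational number $0<b'\le b$. The rational class $(\mathcal D-b'T)|_\Phi$ lies in the cone spanned by those components and $T|_\Phi$. So it is numerically equivalent to an effective $\mathbb Q$-divisor.

Hence there are $l\ge1$ and $\tau\in\operatorname{Pic}^0(\Phi)$ such that $l(\mathcal D|_\Phi+\tau)$ has two nonzero sections $s$ and $ts$. Extract their $l$-th roots on a smooth generically finite cover of $\Phi$ on which the preimage of $\Delta$ is snc.

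The form $\omega'$ maps $\mathcal O(\mathcal D)|_\Phi$ to $\Omega^{q'}_\Phi(\log\Delta)$. So the roots give global logarithmic forms $\sigma$ and $t^{1/l}\sigma$ with values in the unitary flat bundle $\tau$. Such forms are closed [De, Ti]. Hence $dt\wedge\sigma=0$, and so $dt\wedge\omega'=0$ on $\Phi$. This contradicts $dt\wedge\omega\ne0$. ∎

## 4. Vector bundles along small sections

We return to the setting of §2. In §§4–5 we take $K_0=\mathbb C(t)$. The Nullstellensatz over $F$ gives (3.1) for $(X_i,f_i)$ with $\deg\Sigma=O(h_i)$.

We need a uniform bound on intersection numbers. Let $Z/F$ be geometrically integral of dimension $s-1$. Let $G_1,\dots,G_s$ be the hyperplane classes of rational maps, defined over $F$, from $Z$ to projective spaces. On models of $Z_i$ we have
$$G_1\cdots G_s=O(h_i),\qquad G_1\cdots G_{s-1}T=O(1).\tag{4.1}$$
Indeed, by the Segre embedding, these numbers are at most the height and the degree of a projective $F$-variety birational to $Z$. The Chow form of that variety has coefficients in $F$. If $Z$ dominates $X$, then by (3.1) some factors may be replaced by $H_m$, *uniformly in $m$*.

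A chart $W$ of $X$ gives maps from models of $X_i$ to $W$. For almost all $i$, the image is not contained in any given proper closed subset. For a divisor $\mathcal D$ on $W$, define
$$\deg\mathcal D=\lim\beta_i(\mathcal D)/h_i .$$
By (3.1) and (4.1), this is finite, and $\mathcal D\cdot H_m^n=\delta\beta_i(\mathcal D)+O(d^{-m}h_i)$. The functional $\deg$ on $N^1(W)$ is nonnegative on effective divisors. It is therefore a movable curve class.

Let $\mathcal V$ be a vector bundle on $W$, and let $\mathcal V_M$ be its generic fibre tensored with $M$. Every subspace of $\mathcal V_M$ comes from a subbundle on a larger chart. So subspaces and quotients of $\mathcal V_M$ have well-defined degrees and slopes.

**Proposition 4.1.** *Suppose that every nonzero quotient of $\mathcal V_M$ has slope at least $\mu$. Let $\varepsilon>0$. Then for general $P\in\Pi$,*
$$\lim\mu_{\min}(P_i^*\mathcal V)/h_i\ge\mu-\varepsilon .$$

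*Proof.* Let $\xi$ be the tautological class on the bundle $\mathbb P(\mathcal V)$ of rank-one quotients. Choose $A$ very ample on $W$ such that $\xi+A$ is very ample.

Vector bundles on $\mathbb P^1$ split. So if the statement fails, a dense set of points $P\in\Pi$ have lifts $Q_i:\mathbb P^1\to\mathbb P(\mathcal V)$ with $\xi\cdot Q<\mu-\varepsilon$. Call such pairs $(P,Q)$ *bad*. On bad pairs, $(\xi+A)\cdot Q$ is uniformly bounded. In particular, $Q$ is an $F$-point.

Let $Z$ be a component of the Zariski closure of the bad pairs that dominates $X$. It is geometrically integral, since its rational points are dense. Let $r$ and $e$ be the dimension and degree of its generic fibre $Z_M\subset\mathbb P(\mathcal V_M)$.

The Chow form of $Z_M$ spans a line in $(\mathcal V_M^\vee)^{\otimes e(r+1)}$. On a larger chart, this line is a subbundle $\mathcal C$. Passing to larger charts and saturating can only increase the degree of a subsheaf. So all subsheaves of $\mathcal V^\vee$ have slope at most $-\mu$. Maximal slopes with respect to a movable class are additive under tensor products [GKP, Thm 4.2]. Hence
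$$\deg\mathcal C\le-e(r+1)\mu .$$

On models of $Z_i$ and $X_i$ we have $\xi^{r+1}H_m^n=-\mathcal C\cdot H_m^n$. This is the usual equality between the height of a cycle over a curve and the height of its Chow form, applied over a general complete intersection curve of $|d^mH_m|$.

Choose a rational number $\tau\in(\mu-\varepsilon,\mu)$. There is $c_1>0$ such that, for all large $m$,
$$(\xi-\tau h_iT)^{r+1}H_m^n=-\mathcal C\cdot H_m^n-e(r+1)\delta\tau h_i\ge c_1h_i .$$
Apply Lemma 3.1 to the nef classes $\xi+A+|\tau|h_iT$ and $A+(|\tau|+\tau)h_iT$. By (4.1), there is $k$, independent of $m$ and $i$, such that
$$\mathcal D_i=\xi-\tau h_iT+kH_m$$
is big. By (2.1), we can now fix $m$ and $c_2>0$ such that $\lim(\mathcal D_i\cdot Q_i)/h_i\le-c_2$ for all bad pairs.

Embed $Z$ by $(x,q)\mapsto(x,f^m(x),q)$ followed by the Segre map, and let $G$ be the hyperplane class. Then $G\cdot Q$ is uniformly bounded on bad pairs.

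Fix a sufficiently divisible integer $l$, and apply Lemma 3.2 to $l\mathcal D_i$ on the closure of $Z_i$. We get an effective divisor of class
$$l\mathcal D_i+\nu G+(\eta_i+s-1)T,$$
where $\nu$ and $\eta_i=O(h_i)$ do not depend on $l$.

The generic fibre of this divisor has degree bounded in $i$. These divisors therefore define a proper closed subset of $Z_{K_0^*}$. Some bad pair lies outside this subset and in the normal locus. Intersecting with that pair gives $lc_2\le C_1$, where $C_1$ is independent of $l$. This is false for large $l$. ∎

## 5. The cotangent bundle along small sections

The field $F$ is stable under $d/dt$. Put
$$\Omega=\Omega_{M/\mathbb C}\big/\langle da-a'\,dt:a\in F\rangle .$$
This is an extension of $\Omega_{M/F}$ by $M\,dt$, so it has dimension $n+1$. An element $\alpha\in\Omega$ gives rational $1$-forms $\alpha_i$ on the models of $X_i$, compatibly with $f^*$ and with linear dependence.

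Let $W$ be a chart of $X$ on which $t$ is a morphism and such that $(\Omega_W)_M\to\Omega$ is surjective. All sufficiently large charts have these properties. For general $P$, the image of $P_i^*\Omega_W$ in the cotangent space $T^*_{P_i}X_i$ is a vector bundle $\Lambda_i(W,P)$ of rank $n$ on $\mathbb P^1$.

**Proposition 5.1.** *Let $\varepsilon>0$. For general $P\in\Pi$, we have $\lim\deg\Lambda_i(W,P)/h_i\le\varepsilon$.*

*Proof.* On a larger chart, $\Omega$ defines a quotient bundle $\mathcal E$ of the pullback of $\Omega_W$. Pullback of forms induces maps
$$\mathcal E\to\Omega^1_{\mathcal X_i},\qquad P_i^*\mathcal E\to\Omega_{\mathbb P^1}=\mathcal O(-2).$$
The first exists on high models $\mathcal X_i$ of $X_i$, and the second for general $P$. In each case the kernel of $\Omega_W\to\mathcal E$ is killed generically, and therefore everywhere.

We claim that *every subspace of $\Omega=\mathcal E_M$ has degree at most $0$.*

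Suppose not, and choose a subspace $U$ of positive degree and minimal dimension. Let $\mathcal U$ be the corresponding subbundle. Every nonzero quotient of $U$ has degree at least $\deg U>0$. By Proposition 4.1, $P_i^*\mathcal U$ is ample for general $P\in\Pi$. So it maps to zero in $\mathcal O(-2)$.

Consider the elements $\alpha\in\Omega$ such that $P_i^*\alpha_i=0$ for general $P\in\Pi$. They form an $M$-subspace that contains $U$ but not $dt$. This subspace is stable under $f^*$, because $f(\Pi)\subset\Pi$. Hence the increasing sequence
$$U_0=U,\qquad U_{j+1}=U+M\,f^*U_j$$
stabilizes at an $f^*$-stable subspace $U_\infty$ that does not contain $dt$.

Call a subspace $V\subset\Omega$ of dimension $q$ *positive* if, on some model of $X_i$, there is a line bundle $\mathcal L$ with $\beta_i(\mathcal L)>0$ and a map $\mathcal L\to\Omega^q_{\mathcal X_i}$ with generic image $\det V_i$. We have three facts.

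* $U$ is positive.
* If $V$ is positive, so is $Mf^*V$, because $\beta_i$ is invariant under $f_i^*$.
* If $V$ is positive, so is $U+V$. To see this, let $\mathcal Q$ be the quotient bundle of $\mathcal U$ with generic fibre $U/(U\cap V)$, and suppose its rank $a$ is positive. The wedge product $\mathcal L\otimes\bigwedge^a\mathcal U\to\Omega^{q+a}_{\mathcal X_i}$ factors through $\mathcal L\otimes\det\mathcal Q$, and $\deg\mathcal Q>0$.

So $U_\infty$ is positive. This contradicts Proposition 3.3 and proves the claim.

By the claim, all quotients of $\mathcal E_M^\vee$ have nonnegative slope. Proposition 4.1 gives $\lim\mu_{\max}(P_i^*\mathcal E)/h_i\le\varepsilon/n$ for general $P\in\Pi$.

Finally, the maps $\Omega_{\mathbb P^1}\to P_i^*\mathcal E\to\Omega_{\mathbb P^1}$ induced by $t$ and $P_i$ compose to the identity. The cokernel of the first map is therefore torsion-free, so it equals $\Lambda_i(W,P)$. It is a direct summand of $P_i^*\mathcal E$, and the bound follows. ∎

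## 6. The relative canonical class

We again allow both ground fields. Choose a subfield of $F$, finitely generated over $k_0$, over which $(X,f)$ is defined. Fix $m\ge0$.

Weak toroidalization [ADK, Thm 1.1] gives a smooth projective model $S$ of this subfield and a chart $\pi:W\to S$ of $X$ with the following properties.

* The generic fibre of $\pi$ is birational to $X$.
* The maps $x\mapsto x$ and $x\mapsto f^m(x)$ are morphisms $W\to\mathbb P^N$. So $H$ and $H_m$ are defined on $W$.
* There is an snc divisor $\Delta_S$ such that $\Delta=\pi^{-1}(\Delta_S)_{\rm red}$ is snc and $(W,\Delta)\to(S,\Delta_S)$ is log smooth.

Here we have discarded the boundary components not lying over $\Delta_S$. This is harmless, since the map $\pi^*\Omega_S(\log\Delta_S)\to\Omega_W(\log\Delta)$ remains locally split injective. Let $\Omega^{\log}_{W/S}$ be its cokernel, and put $\lambda=\det\Omega^{\log}_{W/S}$.

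We use the following standard consequence of logarithmic base change and toroidal resolution [Ka, Ni].

**(L)** Let $S'\to S$ be a morphism from a smooth projective variety such that the reduced preimage $\Delta_{S'}$ of $\Delta_S$ is an snc divisor. Then $W\times_S(S'\setminus\Delta_{S'})$ has a smooth projective compactification $W'$ mapping to $W$ and $S'$. Its boundary is the reduced preimage of $\Delta_{S'}$ and is snc. The map $W'\to S'$ is log smooth, and $\Omega^{\log}_{W'/S'}$ is the pullback of $\Omega^{\log}_{W/S}$.

**Proposition 6.1.** *Let $\varepsilon>0$. For general $P\in\Pi$, we have $\lambda\cdot P\le\varepsilon$.*

*Proof for $K_0=\mathbb C(t)$.* Cover $W$ by finitely many open sets, on each of which the components of $\Delta$ have equations $x_j$ and $\pi^*\Delta_S$ has an equation $y\in\mathbb C(S)$. Fix $l\ge1$. Take a chart $W'$ dominating $W$, as in §5, on which all the functions $x_j^a/y^b$ with $0\le a,b\le l$ are morphisms to $\mathbb P^1$.

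Let $P$ be general, and let $v$ be a place of $\mathbb C(t)$. Choose one of our open sets containing $P_i(v)$, and evaluate all functions at $P_i$. Then $0\le v(x_j)\le v(y)$. Dirichlet's theorem gives $1\le a\le l$ and $0\le b\le l$ with
$$|a\,v(x_j)-b\,v(y)|\le v(y)/l .$$
For a suitable sign, $u=(x_j^a/y^b)^{\pm1}$ satisfies $0\le v(u)\le v(y)/l$. So $u$ is regular on $W'$ at $P_i(v)$, and $du$ is a local section of $\Lambda_i(W',P)$. In $T^*_{P_i}X_i$ we have $du=\pm a\,u\,dx_j/x_j$.

The forms $dx_j/x_j$, together with $\Omega_W$, generate $\Omega^{\log}_{W/S}$. So at $v$, the lattice $\Lambda_i(W',P)$ contains $\mathfrak m_v^{\lfloor v(y)/l\rfloor}P_i^*\Omega^{\log}_{W/S}$. Summing over $v$ gives
$$\deg P_i^*\lambda\le\deg\Lambda_i(W',P)+\frac nl\deg P_i^*\pi^*\Delta_S .$$
The last degree is $O(h_i)$ and is independent of $P$ and $l$. Take $l$ large and apply Proposition 5.1. ∎

*Proof for $K_0=\mathbb Q$.* Iterating (L) gives a chart $Z$ of $X^r$, with projections $p_j:Z\to W$, such that
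$$K_Z+\Delta_Z=\sum_{j=1}^rp_j^*\lambda+\pi^*(K_S+\Delta_S),\qquad\Delta_Z\le\pi^*\Delta_S .$$
The numbers $A\cdot\mathbf P$ are bounded on $\Pi^r$, and $h_i\to\infty$. So (V) gives $K_Z\cdot\mathbf P\le1$ for general $\mathbf P\in\Pi^r$.

Suppose that the points of $\Pi$ with $\lambda\cdot P>\varepsilon$ are dense. A general $r$-tuple of them gives $r\varepsilon+\pi^*K_S\cdot P\le1$. The second term depends neither on $P$ nor on $r$. This is false for large $r$. ∎

This is the only place where (V) is used.

## 7. Proof of Theorem 2.1

Let $\widetilde X$ be a resolution of $X$. For $k\ge1$, put
$$V_k=H^0(\widetilde X,\omega_{\widetilde X}\otimes L^k).$$
Suppose that $R=\dim V_k\ge1$, and fix a basis. For an $R$-element subset $I\subset\{1,\dots,r\}$, let $[I]$ be the determinant on $X^r$ obtained by evaluating the basis at the points indexed by $I$. A *cross-ratio* is a rational function
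$$\chi=\frac{[I][J]}{[I'][J']}$$
on $X^r$, where $I+J=I'+J'$ as multisets. It does not depend on the basis.

**Lemma 7.1.** *Let $\chi$ be a cross-ratio and let $\varepsilon>0$. For general $\mathbf P\in\Pi^r$, we have $\lim h(\chi(\mathbf P)_i)/h_i\le\varepsilon$.*

*Proof.* Fix $m$, and take $W\to S$ as in §6. Let $Z$ be a chart of $X^r$, birational to the $r$-th fibre power of $W/S$, on which $\chi$ and the projections $p_j$ to $W$ are morphisms. We claim that
$$\Theta=\sum_{j\in I+J}p_j^*(\lambda+kH_m)-\chi^*\mathcal O(1)$$
is pseudoeffective.

By [BDPP], it suffices to show that $\Theta\cdot B\ge0$ for every smooth projective complex curve $B\to Z_{\mathbb C}$ that meets a fixed dense open set. Choose this open set away from $\Delta_S$ and from the zeros of the determinants. Shrink it so that a basis of $V_k$ defined over $k_0(S)$, and the relation $f^*L\cong L^d$, specialize there.

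By (L), we obtain a smooth projective variety $\mathcal Y$ over $B$, with sections $\sigma_1,\dots,\sigma_r$. The sections lie in the smooth locus $\mathcal Y^{\rm sm}$ of $\mathcal Y\to B$. On that locus, logarithmic and ordinary relative differentials agree. Thus $K_{\mathcal Y/B}\cdot\sigma_j=\lambda\cdot\sigma_j$.

Write $kH_m\sim_{\mathbb Q}kH+E$ with $E$ vertical. Take a finite cover $B'\to B$, ramified enough that $E$ becomes integral on $\mathcal Y^{\rm sm}\times_BB'$. Let $\mathcal Y'$ be a resolution of $\mathcal Y\times_BB'$ that is an isomorphism over this open set, and on which the pullback $E'$ of $E$ has snc support. Put
$$\mathcal N=K_{\mathcal Y'/B'}+kH+\lceil E'\rceil .$$

Since $H_m$ is semiample, $\mathcal N-K_{\mathcal Y'/B'}$ is $\mathbb Q$-linearly equivalent to an snc divisor with coefficients in $[0,1)$. The direct image $\mathcal F$ of such a divisor $\mathcal N$ on $B'$ is nef. This is Fujita's theorem [Fu] applied to a cyclic cover; see [Vi, Ch. 2].

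Each $[I]$ gives a regular section of $\bigotimes_{j\in I}\sigma_j^*\mathcal N\otimes(\det\mathcal F)^{-1}$. The rounding has no effect along the sections. Therefore
$$\deg(\chi|_{B'})\le\sum_{j\in I+J}\mathcal N\cdot\sigma_j=[B':B]\sum_{j\in I+J}p_j^*(\lambda+kH_m)\cdot B .$$
This proves the claim.

For $A$ ample and rational $\varepsilon'>0$, the class $\Theta+\varepsilon'A$ is $\mathbb Q$-effective. Since $A\cdot\mathbf P$ is bounded on $\Pi^r$, we get $\Theta\cdot\mathbf P\ge-\varepsilon/3$ for general $\mathbf P$. By (2.1), $H_m\cdot P\le C_0d^{-m}$ on $\Pi$. Take $m$ large at the outset and apply Proposition 6.1. ∎

We now construct coordinates of smaller height. Choose $k$ such that $V_k$ and $V_{k+1}$ generate $\omega_X\otimes L^k$ and $\omega_X\otimes L^{k+1}$ on the smooth locus of $X$. This is possible by Serre's theorem, applied to the direct image of $\omega_{\widetilde X}$.

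Take a countable subfield $F_1\subset F$ over which the following are defined: the system $(X,f)$, all cross-ratios of $V_k$ and $V_{k+1}$, and the open sets of Lemma 7.1 for $\varepsilon=1,\frac12,\frac13,\dots$ Then every cross-ratio of a tuple in $\Pi^r$ that is generic over $F_1$ lies in $F_0$.

Over any countable field of definition, the generic points that belong to $\Pi$ are dense in $X$. Indeed, consider the conditions $\hat h_{f_i}(P_i)\le h_i/j$ for $j\ge1$, together with the avoidance of countably many proper closed subsets. Any finitely many of them can be satisfied, because $\Pi$ is dense. So all can be satisfied, because ultraproducts are countably saturated.

Choose $1+\max(\dim V_k,\dim V_{k+1})$ independent generic points $P^{(1)},P^{(2)},\ldots\in\Pi$ over $F_1$. Let $\Pi'$ be the set of points of $\Pi$ that are generic over the field they generate over $F_1$. This set is dense and stable under $f$. Put
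$$M_0=\{g\in M: g(P)\in F_0\text{ for all }P\in\Pi'\text{ in some nonempty open set}\}.$$
This is a field stable under $f^*$. Evaluating linear relations on $\Pi'$ shows that $M_0$ and $F$ are linearly disjoint over $F_0$.

Choose the basis $s_1,\dots,s_R$ of $V_k$ in which $P^{(1)},\dots,P^{(R+1)}$ map to the standard projective frame. By Cramer's rule, $(s_j/s_1)(P)$ is, up to sign, a cross-ratio of $(P^{(1)},\dots,P^{(R+1)},P)$. So $s_j/s_1\in M_0$. The same argument applies to $V_{k+1}$. Thus
$$V_k=s\cdot FV^0,\qquad V_{k+1}=s'\cdot FV^1,$$
for sections $s,s'$ and finite-dimensional $F_0$-subspaces $V^0,V^1\subset M_0$ containing $1$.

Since $X$ is normal, a rational section $u$ of $L$ is regular exactly when $uV_k\subset V_{k+1}$. Hence
$$H^0(X,L)=(s'/s)\,\{g\in FV^1:gV^0\subset FV^1\}.$$
By linear disjointness, the space in braces has a basis in $M_0$.

Use this basis as homogeneous coordinates. A dense set of points $(P,f(P))$ of the graph of $f$ then has coordinates in $F_0$. So the graph is defined over $F_0$, and its Chow form has height $o(h_i)$. This contradicts the minimality of $h_i$. ∎

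## 8. Proofs of the main theorems

Periodic points of polarized endomorphisms are Zariski dense [Fa, Thm 5.1]. This has two consequences for a polarized map defined over an algebraically closed field $\kappa$.

* Every preperiodic subvariety over an extension of $\kappa$ is defined over $\kappa$, since its preperiodic points are dense and $\kappa$-rational.
* If the map is an iterate $f^p$ of an endomorphism $f$ of $\mathbb P^N$, then $f$ is defined over $\kappa$, since it preserves the set of preperiodic points.

**Lemma 8.1.** *Let $\kappa\subset\kappa'$ be algebraically closed fields of characteristic zero. Let $g$ be a polarized endomorphism of a projective variety $X/\kappa$. Let $u:X_{\kappa'}\to Z$ be a surjection onto a normal projective variety, with $ug=fu$ for an endomorphism $f$ of $Z$. Then $(Z,f)$ is isomorphic to a pair defined over $\kappa$.*

*Proof.* Let $\mathcal R\subset X^2_{\kappa'}$ be the union of the components of $X\times_ZX$ that dominate $Z$. These components have equal dimension, and the finite map $g\times g$ sends each onto one of them. So they are preperiodic, and $\mathcal R$ is defined over $\kappa$.

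Embed $Z$ in a projective space, spread out, and specialize at a general $\kappa$-point. We obtain a surjection $u_0:X\to Z_0$ over $\kappa$ such that:

* $Z_0$ is normal, with the same dimension and degree as $Z$;
* $u_0^*\mathcal O(1)\equiv u^*\mathcal O(1)$;
* $u_0p_1=u_0p_2$ on $\mathcal R$.

The image of $(u,u_0)$ maps to $Z$ birationally by the third property, and finitely by the second. Since $Z$ is normal, $u_0=\gamma u$ for a morphism $\gamma:Z\to Z_{0,\kappa'}$.

Now $\gamma^*\mathcal O(1)\equiv\mathcal O(1)$, so $\gamma$ is finite of degree one. It is therefore an isomorphism. The graph of $\gamma f\gamma^{-1}$ is the image of $(u_0,u_0g)$, which is defined over $\kappa$. ∎

**A common construction.** Let $f_i$ be degree $d$ endomorphisms of $\mathbb P^N$ over fields $K_i$ with $[K_i:K_0]\le D$. Let $f$ and $K^*$ be their ultraproducts.

Let $\mathsf R$ be the Weil restriction of $\mathbb P^N$ from $K^*$ to $K_0^*$, with the induced endomorphism $g$. Let $u:\mathsf R_{K^*}\to\mathbb P^N$ be the natural map, so that $ug=fu$. The norm of $\mathcal O(1)$ polarizes $g$. Under the identification $\mathsf R(K_0^*)=\mathbb P^N(K^*)$, canonical heights agree up to a constant factor.

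Let $\Pi\subset\mathsf R(K_0^*)$ be any forward-invariant set. The Zariski closures of $g^j(\Pi)$ decrease, so from some $j$ on they equal a fixed closed set $\mathsf Y$. Since $g(\mathsf Y)=\mathsf Y$, some iterate $g^p$ fixes each component.

Normalize a positive-dimensional component of $\mathsf Y$ and embed it by a high power of the polarization. The result is a system $(X,g^p)$ over $K_0^*$ in which the lifts of points of $\Pi$ are dense. We call these the *systems of $\Pi$*.

**Proof of Theorem A.** Suppose that $f_i$ violates the statement with $C=i$. Let $\Pi$ be the ultraproduct of the sets $\{\hat h_{f_i}=0\}\subset\mathbb P^N(K_i)$.

By Theorem 2.1, every system of $\Pi$ has $h(X_i,g_i^p)=0$. So $(X_i,g_i^p)$ is defined over $\mathbb C$ in suitable coordinates, and its rational periodic points are dense. The isolated points of $\mathsf Y_i$ are also rational and periodic.

The closed sets $u(\mathsf Y_i)$ have bounded degree. They contain $f_i^j(\{\hat h_{f_i}=0\})$, and hence all rational periodic points. By the previous paragraph, rational periodic points are dense in them. So $u(\mathsf Y_i)$ is the set $Y$ of the theorem, and (1) and (2) hold. Lemma 8.1, applied to the normalizations of its components, gives (3). This contradicts the choice of $f_i$. ∎

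*Remark.* The same proof applies to invariant subvarieties of $\mathbb P^N$ of bounded degree. With Zarhin's trick, as in [Fa, Cor. 2.4], and the Lang–Néron theorem, it recovers the torsion theorem of [LY].

**Proof of Theorem B.** Apply Theorem A over $K(x)$. The point $f^C(x)$ lies on a geometrically irreducible subvariety $Z$ with $\deg Z\le C$ and $f^{C!}(Z)=Z$. Since $f$ is not isotrivial, $Z\ne\mathbb P^N$.

The subvarieties with these properties form a constructible subset of a finite union of Chow varieties. This subset gains no new points over algebraically closed extensions of $\overline K$, so it is finite. As $f$ varies, these finite sets are the fibres of one constructible family. Their size is therefore bounded in terms of $N,d,C$.

The preimage under $f^C$ of the union of these subvarieties is a proper closed subset of bounded degree. It lies on a hypersurface of bounded degree, which contains every $x$. ∎

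**Proof of Theorem C.** Suppose that $f_i$ violates the statement with $C=i$ and $c=1/i$. Put $\eta_i=\max(1,h_{\mathcal M}(f_i))$ and
$$\Pi=\{(P_i):\hat h_{f_i}(P_i)=o(\eta_i)\}.$$
The closure of $\Pi$ in $\mathbb P^N_{K^*}$ is forward-invariant, so by the choice of $f_i$ it is all of $\mathbb P^N$. Hence some system $(X,g^p)$ of $\Pi$ maps onto $\mathbb P^N$.

If $\eta_i=O(h(X_i,g_i^p))$, we contradict Theorem 2.1. So $h(X_i,g_i^p)=o(\eta_i)$. In suitable coordinates, $(X,g^p)$ is then defined over the subfield $F'\subset K_0^*$ of sequences of height $o(\eta_i)$.

By Lemma 8.1, $f^p$ is conjugate to a map defined over $\overline{F'}$, and hence so is $f$. The coordinates of the moduli point of $f$ are therefore algebraic over $F'$. This gives $h_{\mathcal M}(f_i)=o(\eta_i)$, which is absurd. ∎

**Proof of Theorem D.** Take $K_0=\mathbb Q$. Here $h(X,f)\ge1$ always, so Theorem 2.1 applies to every system.

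Suppose that $f_i$ has at least $i$ rational preperiodic points, and let $\Pi$ be the ultraproduct of these sets of points. By Theorem 2.1, $\mathsf Y$ has no positive-dimensional component. So $\Pi\subset g^{-j}(\mathsf Y)$ is finite, a contradiction.

The height bound is proved exactly as in Theorem C. In this case $1\le h(X_i,g_i^p)=o(\eta_i)$ forces $\eta_i\to\infty$. So $F'$ is again a field, and $\eta_i=h_{\mathcal M}(f_i)$. ∎
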